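\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eop}{\hfill$\square$\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title{A sharp Bernstein's Inequality and Heat Smoothing\\ in Gauss Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $2\le p<\infty$ and $0<\al\le1$. We prove that the semigroup $e^{-t(-\Delta)^\al}$ contracts the $L^p$ norm of a function with no frequencies in the ball of radius $R$ at the rate $R^{2\al}/(p-1)^\al$, and that this is the best rate valid in all dimensions. As a consequence, the nonlinear Bernstein's inequality of Chen, Miao and Zhang holds with absolute constants. The same argument proves the Gaussian form of the Mendel--Naor heat smoothing conjecture for every $p\ge2$, with the optimal rate.
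\end{abstract}

\section{Introduction}

Let $\Lambda=(-\Delta)^{1/2}$ and $0<\al\le 1$, and consider the transport-diffusion equation
\[
\pa_t\theta+u\cdot\nabla\theta+\Lambda^{2\al}\theta=0,\qquad \operatorname{div}u=0,\qquad x\in\R^d,\ t>0 .
\]
The dissipative quasi-geostrophic equation is of this type. To estimate a dyadic block $\Delta_j\theta$ in $L^p$, one must know that the dissipation damps it at the rate suggested by its frequency. This amounts to the inequality
\begin{equation}\label{1.1}
\re\int_{\R^d}\Lambda^{2\al}f\,|f|^{p-2}\bar f\,dx\ge c\,R^{2\al}\|f\|_p^p
\qquad\text{if}\quad \supp\hat f\subset\{|\xi|\ge R\}.
\end{equation}
For $\al=1$ and spectrum in an annulus, \eqref{1.1} goes back to Danchin \cite{Dan} and Planchon \cite{Pl}. The fractional version appears in Wu \cite{Wu}. Chen, Miao and Zhang \cite{CMZ} derived it for $p\in[2,\infty)$ from their Bernstein's inequality
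\begin{equation}\label{1.2}
c_p2^{\frac{2\al j}p}\|\Delta_jf\|_p\le\big\|\Lambda^\al(|\Delta_jf|^{\frac p2})\big\|_2^{\frac2p}
\le C_p2^{\frac{2\al j}p}\|\Delta_jf\|_p,\qquad 0\le\al\le1,
\end{equation}
where $f$ is real and the symbol of $\Delta_j$ is supported in $\frac34\le2^{-j}|\xi|\le\frac83$. Chamorro and Lemari\'e-Rieusset \cite{CL} and Li \cite{Li} gave semigroup proofs of \eqref{1.1} which cover $1<p<\infty$, and Li showed that for $\al<1$ the constant may be chosen to depend on $(d,\al)$ only. Li and Sire \cite{LS} found counterexamples for $\al>1$.

The constants produced by these proofs depend on the dimension.\footnote{For $\al=1$, a bound $c\,(p-1)/p^2$ with an absolute $c$ is stated in \cite{Li}. It is deduced by interpolating under the spectral constraint, a step which the Riesz--Thorin theorem does not cover; this obstacle is pointed out in \cite[Section 4]{LS}. For $p<2$, \eqref{1.1} in fact fails uniformly in $d$, see Section 5.3.} Our first purpose is to remove this dependence and to find the best constant.

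\begin{Theorem}[Sharp Bernstein's inequality]\label{Thm1}
Let $d\ge1$, $p\in[2,\infty)$, $\al\in(0,1]$ and $R>0$. If $f\in L^p(\R^d)$ and $\supp\hat f\subset\{|\xi|\ge R\}$, then
\begin{equation}\label{1.3}
\|e^{-t\Lambda^{2\al}}f\|_p\le\exp\Big(-\frac{R^{2\al}t}{(p-1)^\al}\Big)\|f\|_p,\qquad t\ge0 .
\end{equation}
If in addition $f$ is in the $L^p$ domain of $\Lambda^{2\al}$, then
\begin{equation}\label{1.4}
\re\int_{\R^d}\Lambda^{2\al}f\,|f|^{p-2}\bar f\,dx\ge\frac{R^{2\al}}{(p-1)^\al}\,\|f\|_p^p .
\end{equation}
For each $p$ and $\al$, the number $(p-1)^{-\al}$ is the largest constant for which either inequality holds in all dimensions, even for real $f$.
\end{Theorem}

For the two-sided inequality we obtain the following.

\begin{Theorem}\label{Thm2}
Let $d\ge1$, $p\in[2,\infty)$ and $\al\in[0,1]$. If $f\in L^p(\R^d)$ is real and $\supp\hat f\subset\{R_1\le|\xi|\le R_2\}$ with $R_1>0$, then
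\begin{gather}
\frac{pR_1}{2(p-1)}\,\|f\|_p^{\frac p2}\le\big\|\nabla(|f|^{\frac p2})\big\|_2\le\frac{pR_2}2\,\|f\|_p^{\frac p2},\label{1.5}\\
\frac{R_1^{1+\al}}{51p^2R_2}\,\|f\|_p^{\frac p2}\le\big\|\Lambda^\al(|f|^{\frac p2})\big\|_2\le\Big(\frac{pR_2}2\Big)^{\al}\|f\|_p^{\frac p2}.\label{1.6}
\end{gather}
For $p>2$, both constants in \eqref{1.5} and the upper constant in \eqref{1.6} are the best ones valid in all dimensions. Moreover, \eqref{1.2} holds with $c_p=10^{-3}$ and $C_p=3$ for all $d$, $p$ and $\al$.
\end{Theorem}

Our second purpose is to settle the corresponding question in Gauss space. Let $\gamma$ be the standard Gaussian measure on $\R^d$ and $L=\Delta-x\cdot\nabla$. We say that $f$ is in the $k$-tail if it is orthogonal in $L^2(\gamma)$ to all polynomials of degree less than $k$. The Gaussian form of the heat smoothing conjecture of Mendel and Naor \cite[Remark 5.5]{MN} asks whether such $f$ satisfy $\|e^{tL}f\|_p\le e^{-c_pkt}\|f\|_p$, with $c_p>0$ independent of $d$ and $k$.

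For $p\ge2$, an argument of Meyer gives the factor $e^{-c_pk\min(t,t^2)}$, see \cite[Lemma 5.4]{MN}. The case $k=1$ is known \cite{CGR,HMO}. Eskenazis and Ivanisvili proved the weaker inequality $\|Lf\|_p\ge c_pk\|f\|_p$ for $d=1$ \cite{EI2}, and dimension-free versions with a smaller power of $k$ \cite{EI1}. Very recently Heilman and Ivanisvili \cite{HI} disproved the conjecture for $1<p<2$. For $p>2$ the best result we know of is due to Cortooms \cite{Cor}, as reported in \cite{HI}. It gives a rate of order $k/(p(1+\log k)^2)$ on the Hamming cube, and hence in Gauss space. We remove the logarithms in Gauss space and determine the constant.

\begin{Theorem}\label{Thm3}
Let $d,k\ge1$ and $p\in[2,\infty)$. If $f\in L^p(\gamma)$ is in the $k$-tail, then
\begin{equation}\label{1.7}
\|e^{tL}f\|_{L^p(\gamma)}\le e^{-\frac{2kt}p}\|f\|_{L^p(\gamma)},\qquad t\ge0 .
\end{equation}
In particular $\|Lf\|_{L^p(\gamma)}\ge\frac{2k}p\|f\|_{L^p(\gamma)}$ for polynomials in the $k$-tail. In \eqref{1.7}, $\frac2p$ cannot be replaced by a larger number independent of $k$, even for $d=1$.
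\end{Theorem}

\begin{Remark}\rm
The range $p\ge2$ is also sharp. For $1<p<2$ the examples of \cite{HI} show that \eqref{1.1} has no positive dimension-free constant (Section 5.3). Thus the best dimension-free constant in \eqref{1.1} is now known for all $1<p<\infty$ and $0<\al\le1$.
\end{Remark}

\begin{Remark}\rm
We do not determine the best constants in a fixed dimension, and the lower constant in \eqref{1.6} is not claimed to be optimal. Our method uses the complex structure of $\C^d$, and it does not prove the Mendel--Naor conjecture on the Hamming cube for $p>2$.
\end{Remark}

\begin{Remark}\rm
The main novelty is in the lower bounds. Dimension-free upper bounds of Bernstein--Markov type in Gauss space were recently obtained for even $p$ by Kosov \cite{Ko}, and for all $p\ge2$ in \cite{CCLZ} and \cite{Iva}.
\end{Remark}

\begin{Remark}\rm
We view $f$ as a functional on entire functions, and show that its norm on a family of weighted $L^{q}$ spaces, $q=p/(p-1)$, is a log-convex function of time. The decay at large times then controls all times. This scheme comes from the proof by Berndtsson and Lempert \cite{BL} of the sharp Ohsawa--Takegoshi theorem, and the use of $|F|^{q-2}$ as a weight for $q\le2$ comes from Berndtsson and P\u aun \cite{BP}. Applied to our weights, their general convexity theorems lose a term proportional to $d$. We avoid the loss by exploiting the heat equation which the weights satisfy.
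\end{Remark}

\noindent{\bf Notation:} Throughout, $p\in[2,\infty)$ and $q=p/(p-1)\in(1,2]$, except in Section 5.3. We write $z=x+iy\in\C^d$, $\pa_j=\pa/\pa z_j$ and $\bar\pa_j=\pa/\pa\bar z_j$. Subscripts $j,\bar k$ on a function denote these derivatives, $|\pa F|^2=\sum_j|F_j|^2$, and a dot denotes $\pa_t$. In Sections 2, 3, 4.1 and 6, an integral with no measure indicated is taken over $\C^d$ with Lebesgue measure. The constants $C,c>0$ in the proofs may depend on $d$ and on other fixed data. None of them survives in the final inequalities.

\section{Gaussian weights on $\C^d$}

We treat both settings at once by means of a parameter $\kappa\in\{0,1\}$. If $\kappa=0$, let $\mu$ be Lebesgue measure on $\R^d$ and $\cT=\{h:\hat h\in C_c^\infty\}$. If $\kappa=1$, let $\mu=\gamma$ and let $\cT$ be the space of polynomials. In both cases $\cT$ is dense in $L^r(\mu)$ for $1\le r<\infty$, and its elements extend to entire functions. Put
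\[
L=\sum_j(\pa_j^2-\kappa z_j\pa_j),\qquad D_j=\pa_j+\kappa z_j,\qquad \bar D_j=\bar\pa_j+\kappa\bar z_j .
\]
On $\cT$, $L$ is the Laplacian or the Ornstein--Uhlenbeck operator, and $e^{tL}\cT\subset\cT$.

For $t>0$ let $\rho_t=c_te^{-Q_t}$, where
\[
\begin{array}{lll}
Q_t=\dfrac{|y|^2}t, & c_t=(\pi t)^{-d/2} & \text{if }\kappa=0,\\[3mm]
Q_t=\dfrac{|x|^2}{e^t+1}+\dfrac{|y|^2}{e^t-1},\quad & c_t=\pi^{-d}(e^{2t}-1)^{-d/2}\quad & \text{if }\kappa=1 .
\end{array}
\]
These are the weights of the Segal--Bargmann transform, see \cite{DH}. The measure $\rho_t$ is the convolution of $\mu$ with the centered Gaussian measure on $\C^d$ whose $2d$ real coordinates are independent and have variance $\frac12\int_0^te^{\kappa s}ds$.

For $F$ entire and $r>1$, set
\[
M_r(t,F)=\int|F|^r\rho_t,\qquad \cA^r=\{F\text{ entire}:\ M_r(t,F)<\infty\text{ for all }t>0\}.
\]
Since $|F|^r$ is subharmonic,
\begin{equation}\label{2.1}
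\|F\|_{L^r(\mu)}^r\le M_r(s,F)\le M_r(t,F),\qquad 0<s<t .
\end{equation}
If $F\in\cT$, then $M_r(t,F)\le Ce^{Ct}$, and $M_r(t,F)\to\|F\|^r_{L^r(\mu)}$ as $t\to0$. For $\kappa=0$ this follows from the Paley--Wiener estimates.

One checks that $\kappa z_j-\pa_jQ_t=e^{\kappa t}\bar\pa_jQ_t$, that is, $D_j\rho_t=-e^{\kappa t}\bar\pa_j\rho_t$. The heat equation for $\rho_t$ can therefore be written in three ways:
\begin{equation}\label{2.2}
\dot\rho_t=e^{\kappa t}\sum_j\pa_j\bar\pa_j\rho_t=-\sum_j\pa_jD_j\rho_t=-\sum_k\bar\pa_k\bar D_k\rho_t .
\end{equation}
The last two operators commute and do not depend on $t$. Hence
\begin{equation}\label{2.3}
\ddot\rho_t=\sum_{j,k}\pa_j\bar\pa_kD_j\bar D_k\rho_t .
\end{equation}
We also note that any smooth positive $w=e^{-\varphi}$ satisfies
\begin{equation}\label{2.4}
D_j\bar D_kw=w^{-1}D_jw\,\bar D_kw-\varphi_{j\bar k}\,w .
\end{equation}
The next two lemmas are computations, which we carry out in the Appendix.

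\begin{Lemma}\label{Lem2.1}
{\rm(i)} We have $(Q_t)_{j\bar k}=a_t\delta_{jk}$ with $a_t>0$, and
\[
\sum_j|\pa_j\dot Q_t|^2=a_t\ddot Q_t,\qquad \frac{d^2}{dt^2}\log c_t\le\frac d{2t^2}.
\]
{\rm(ii)} For each $t_0>0$ there is $C$ such that, for all $t\ge t_0$ and $z\in\C^d$,
\begin{equation}\label{2.5}
\sum_{n=0}^3|\pa_t^n\rho_t|\le C\rho_{t+1},\qquad
\sum_j\frac{|D_j\rho_t|^2}{\rho_t}+\sum_{j,k}|D_j\bar D_k\rho_t|\le Ce^{\kappa t}\rho_{t+1}.
\end{equation}
\end{Lemma}

\begin{Lemma}\label{Lem2.2}
Let $r>1$, $0\not\equiv F\in\cA^r$, $U=|F|^r$ and $M(t)=M_r(t,F)$. Then $M$ is $C^2$ on $(0,\infty)$, and the following hold. All integrals converge absolutely, and derivatives of $U$ are computed off the zero set of $F$.

\noindent{\rm(i)} We have
\begin{equation}\label{2.6}
\dot M=\frac{r^2}4e^{\kappa t}\int|F|^{r-2}|\pa F|^2\rho_t,\qquad
\ddot M=\frac{r^2}4\int|F|^{r-2}\sum_{j,k}F_j\overline{F_k}\,D_j\bar D_k\rho_t .
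\end{equation}
{\rm(ii)} If $r\le2$, $H\in\cA^r$ and $\int|H|^2|F|^{r-2}\rho_t<\infty$, then
\begin{equation}\label{2.7}
\int|F|^{r-2}\bar FH\,\dot\rho_t=\frac r2\int|F|^{r-2}H\sum_k\overline{F_k}\,\bar D_k\rho_t .
\end{equation}
{\rm(iii)} If $F\in\cT$, then $\dot M=-\int(LU)\rho_t$. If moreover $r\ge2$, then $\ddot M=\int U^{-1}|LU|^2\rho_t$.
\end{Lemma}

We shall use H\"ormander's estimate in the following form, see \cite{Ho} and \cite[Th\'eor\`eme 4.1]{De}.

\begin{Lemma}\label{Lem2.3}
Let $\phi$ be smooth and strictly plurisubharmonic on $\C^d$, and let $g=\sum g_kd\bar z_k$ be smooth with $\bar\pa g=0$. Suppose that $B\ge0$, $\int Be^{-\phi}<\infty$, and
\[
\Big|\sum_kg_k\bar\xi_k\Big|^2\le B\sum_{j,k}\phi_{j\bar k}\xi_j\bar\xi_k\qquad\text{for all }\xi\in\C^d .
\]
Then $\bar\pa u=g$ has a solution with $\int|u|^2e^{-\phi}\le\int Be^{-\phi}$.
\end{Lemma}

The last lemma of this section links the weights with the semigroup. Its proof is a monotonicity argument of the kind used by Janson \cite{Ja} for complex hypercontractivity.

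\begin{Lemma}\label{Lem2.4}
For $h\in\cT$ and $t>0$ we have $M_q(t,e^{ptL/4}h)\le\|h\|^q_{L^q(\mu)}$.
\end{Lemma}

\noindent{\it Proof:} We may assume $h\not\equiv0$. Fix $t$, put $F=e^{ptL/4}h$, and let $U$ and $M$ be as in Lemma \ref{Lem2.2} with $r=q$. Off the zeros of $F$,
\[
LU=\frac q2|F|^{q-2}\bar FLF-\frac{q(2-q)}4|F|^{q-4}\bar F^2\sum_jF_j^2 .
\]
By Lemma \ref{Lem2.2}(iii) and \eqref{2.6},
\[
\frac q2\re\int|F|^{q-2}\bar F(LF)\rho_t\le-\dot M+\frac{q(2-q)}4\int|F|^{q-2}|\pa F|^2\rho_t
\le-\dot M+\frac{2-q}q\dot M=-\frac2p\dot M .
\]
Consequently
\[
\frac d{dt}M_q(t,e^{ptL/4}h)=\dot M+\frac{pq}4\re\int|F|^{q-2}\bar F(LF)\rho_t\le0 .
\]
As $t\to0$, $M_q(t,e^{ptL/4}h)$ tends to $\|h\|_{L^q(\mu)}^q$ by dominated convergence. \eop

\section{A sharp Bernstein's inequality}

The following proposition is the core of the paper. It turns a large-time estimate with an arbitrary constant into an estimate for all times with constant one.

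\begin{Proposition}\label{Prop3.1}
Let $f\in L^p(\mu)$ and $\ell(F)=\int_{\R^d}fF\,d\mu$. Suppose that there are $K,C_0,T>0$ such that
\begin{equation}\label{3.1}
|\ell(F)|^q\le C_0e^{-Kt}M_q(t,F)\qquad\text{for all }t\ge T,\ F\in\cA^q .
\end{equation}
Then
\begin{equation}\label{3.2}
\|e^{tL}f\|_{L^p(\mu)}\le e^{-\frac{4Kt}{pq}}\|f\|_{L^p(\mu)},\qquad t\ge0 .
\end{equation}
\end{Proposition}

\noindent{\it Proof:} We may assume $f\ne0$.

\medskip
\noindent{\bf Step 1. Regularization of the weights}

We first average the weights in time, so that they all define the same space of entire functions. Given $\lambda>0$, let $\nu$ be the probability measure on $(0,\infty)$ with density proportional to $s^de^{-\lambda s}$. Set
\[
w_t=\int_0^\infty\rho_{t+s}\,d\nu(s),\qquad N(t,F)=\int|F|^qw_t=\int_0^\infty M_q(t+s,F)\,d\nu(s).
\]
A change of variable gives $w_{t+1}\le e^\lambda w_t$. By \eqref{2.5} it follows that
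\begin{equation}\label{3.3}
|\pa_t^nw_t|\le Cw_t,\qquad n=1,2,3,\quad t\ge t_0>0 .
\end{equation}
In particular $\log w_t$ is locally Lipschitz in $t$, uniformly in $z$.

We claim that the smooth function $\varphi=-\log w_t$ is strictly plurisubharmonic. This is an instance of the complex Pr\'ekopa theorem \cite{Be}, and here is a direct proof. Up to a constant factor, $w_t=\int_t^\infty e^{-\Phi(s)}ds$, where
\[
\Phi(s)=Q_s(z)-\log c_s-d\log(s-t)+\lambda(s-t).
\]
Lemma \ref{Lem2.1}(i) gives $\Phi''(s)>\ddot Q_s\ge0$. Fix $z$ and $\xi\ne0$. Let $\E$ be the expectation for the probability density proportional to $e^{-\Phi}$ on $(t,\infty)$, and let $Y(s)=\sum_j\xi_j\pa_jQ_s$. The Brascamp--Lieb variance inequality \cite{BrL}, applied to the real and imaginary parts of $Y$, says that $\E|Y-\E Y|^2\le\E(|Y'|^2/\Phi'')$. By Lemma \ref{Lem2.1}(i), $|Y'|^2\le a_s\ddot Q_s|\xi|^2$. Hence
\[
\sum_{j,k}\varphi_{j\bar k}\xi_j\bar\xi_k=|\xi|^2\,\E a_s-\E|Y-\E Y|^2\ge|\xi|^2\,\E\Big[a_s\Big(1-\frac{\ddot Q_s}{\Phi''}\Big)\Big]>0 .
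\]

\noindent{\bf Step 2. The extremal function}

Let $X$ be the space of entire $F$ with $N(t,F)<\infty$. It is a closed subspace of $L^q(w_t)$, and it does not depend on $t>0$ by \eqref{3.3}. From \eqref{2.1} we get $X\subset\cA^q$ and
\begin{equation}\label{3.4}
\|F\|^q_{L^q(\mu)}\le M_q(t,F)\le N(t,F).
\end{equation}
So $\ell$ is continuous on $X$. Each element of $\cT$ lies in $X$ once $\lambda$ is large, and we take $\lambda$ so large that $\ell\not\equiv0$ on $X$. Define
\[
m(t)=\min\{N(t,F):\ F\in X,\ \ell(F)=1\}.
\]
The minimum is attained because $X$ is reflexive. The function $m$ is positive, and it is continuous by \eqref{3.3}. Our aim is to show that $\log m$ is concave.

Fix $t>0$ and write $w=w_t=e^{-\varphi}$. Multiplying $\ell$ by a constant only adds a constant to $\log m$, so in Steps 2--4 we assume $m(t)=1$. Let $F$ be a minimizer at time $t$. Denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the inner product and norm of $L^2(|F|^{q-2}w)$, and by $\cO$ the subspace of entire functions. Since $q\le2$, the weight is locally bounded below, so $\cO$ is closed. Let $\Pi$ be the orthogonal projection onto $\cO$.

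We have $F\in\cO$ and $\|F\|=1$. H\"older's inequality gives $N(t,H)\le\|H\|^q$, so $\cO\subset X$. For $H\in\cO$, the first variation of $N(t,\cdot)$ at $F$ vanishes in the direction $H-\ell(H)F$ and in its complex multiples. Thus
\begin{equation}\label{3.5}
\ell(H)=\langle H,F\rangle,\qquad H\in\cO .
\end{equation}

Now put
\[
W=\frac q2\sum_jF_j\frac{D_jw}w=\frac q2\sum_jF_j(\kappa z_j-\varphi_j),\qquad
B=\frac{q^2}4\sum_{j,k}\varphi_{j\bar k}F_j\overline{F_k}\ge0 .
\]
By \eqref{2.6} and the first bound in \eqref{2.5},
\begin{equation}\label{3.6}
\int_0^\infty\!\!\int|F|^{q-2}|\pa F|^2e^{\kappa(t+s)}\rho_{t+s+1}\,d\nu(s)
\le C\int_0^\infty\dot M_q(t+s+1,F)\,d\nu(s)\le CN(t+2,F)<\infty .
\end{equation}
The Cauchy--Schwarz inequality gives $|D_jw|^2/w\le\int_0^\infty|D_j\rho_{t+s}|^2\rho_{t+s}^{-1}\,d\nu(s)$. Therefore \eqref{3.6} and the second bound in \eqref{2.5} show that $\|W\|<\infty$. They also allow us to integrate \eqref{2.6} and \eqref{2.7}, taken at time $t+s$, against $d\nu(s)$. Using \eqref{2.4}, we obtain
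\begin{gather}
\int|F|^{q-2}\bar FH\,\dot w=\langle H,W\rangle\qquad(H\in\cO),\label{3.7}\\
\int|F|^q\,\ddot w=\|W\|^2-\int B|F|^{q-2}w .\label{3.8}
\end{gather}
In particular the last integral is finite.

\medskip
\noindent{\bf Step 3. The $\bar\pa$ estimate}

We have $\bar\pa_kW=-\frac q2\sum_j\varphi_{j\bar k}F_j$. Hence, by the Cauchy--Schwarz inequality for the form $(\varphi_{j\bar k})$,
\[
\Big|\sum_k\bar\pa_kW\,\bar\xi_k\Big|^2\le B\sum_{j,k}\varphi_{j\bar k}\xi_j\bar\xi_k .
\]
Since $q\le2$, the complex Hessian of $\phi_\delta=\varphi+(1-\frac q2)\log(|F|^2+\delta)$ dominates that of $\varphi$ for every $\delta>0$. Lemma \ref{Lem2.3}, with $g=\bar\pa W$, yields entire functions $H_\delta=W-u$ such that
\[
\int|W-H_\delta|^2(|F|^2+\delta)^{\frac q2-1}w\le\int Be^{-\phi_\delta}\le\int B|F|^{q-2}w .
\]
The functions $H_\delta$, $\delta\le1$, are bounded in $L^2_{loc}$, so they converge locally uniformly along a sequence $\delta\to0$. By Fatou's lemma the limit belongs to $\cO$, and
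\[
\|W-\Pi W\|^2\le\int B|F|^{q-2}w .
\]
Inserting this in \eqref{3.8} gives
\begin{equation}\label{3.9}
\int|F|^q\,\ddot w\le\|\Pi W\|^2 .
\end{equation}

\noindent{\bf Step 4. Concavity of $\log m$}

By \eqref{3.7}, the number $b=\int|F|^q\dot w=\langle F,W\rangle$ is real. Let $H=bF-\Pi W\in\cO$. Then
\[
\langle H,F\rangle=0,\qquad\langle H,W\rangle=-\|H\|^2,\qquad\|\Pi W\|^2=b^2+\|H\|^2 .
\]
By \eqref{3.5}, $\ell(F+\ep H)=1$ for all real $\ep$. The concavity of $s\mapsto s^{q/2}$ gives, almost everywhere,
\[
|F+\ep H|^q\le|F|^q+q\ep|F|^{q-2}\re(\bar FH)+\frac q2\ep^2|F|^{q-2}|H|^2 .
\]
We integrate this against $w_{t+\ep}$. By \eqref{3.3}, $w_{t+\ep}=w+\ep\dot w+\frac12\ep^2\ddot w+O(|\ep|^3w)$. Using \eqref{3.7} and \eqref{3.9}, we find
\begin{align*}
m(t+\ep)&\le1+b\ep+\frac{\ep^2}2\Big(\int|F|^q\ddot w+2q\re\langle H,W\rangle+q\|H\|^2\Big)+O(|\ep|^3)\\
&\le1+b\ep+\frac{\ep^2}2\Big(b^2-(q-1)\|H\|^2\Big)+O(|\ep|^3)\\
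&\le e^{b\ep}+O(|\ep|^3).
\end{align*}
Thus at every $t>0$,
\[
\limsup_{\ep\to0}\frac{\log m(t+\ep)+\log m(t-\ep)-2\log m(t)}{\ep^2}\le0 .
\]
A continuous function with this property is concave.

\medskip
\noindent{\bf Step 5. Conclusion}

We return to the original normalization of $\ell$. By \eqref{3.1} and \eqref{3.4}, the concave function $\log m(t)-Kt$ is bounded below on $[T,\infty)$. It is therefore nondecreasing on $(0,\infty)$. By \eqref{3.4} and H\"older's inequality, $m(s)\ge\|f\|_{L^p(\mu)}^{-q}$ for every $s>0$. Letting $s\to0$, we conclude that $m(t)\ge e^{Kt}\|f\|_{L^p(\mu)}^{-q}$. In other words,
\[
|\ell(F)|^q\le e^{-Kt}\|f\|^q_{L^p(\mu)}N(t,F),\qquad F\in X,\ t>0 .
\]
If $F\in\cT$, then $M_q(\cdot,F)$ is continuous and grows at most exponentially, so $N(t,F)\to M_q(t,F)$ as $\lambda\to\infty$. We take $F=e^{ptL/4}h$ with $h\in\cT$. The symmetry of the semigroup and Lemma \ref{Lem2.4} give
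\[
\Big|\int_{\R^d}(e^{ptL/4}f)\,h\,d\mu\Big|\le e^{-Kt/q}\|f\|_{L^p(\mu)}\|h\|_{L^q(\mu)} .
\]
Since $\cT$ is dense in $L^q(\mu)$, this is \eqref{3.2}. \eop

We can now prove the inequalities of Theorem \ref{Thm1}. All optimality statements are proved in Section 5.

\medskip
\noindent{\it Proof of \eqref{1.3} and \eqref{1.4}:} Take $\kappa=0$, and assume first that $\hat f\in C_c^\infty(\{|\xi|>R\})$. We check \eqref{3.1} with $K=q^2R^2/4$. By a finite partition of unity, we may suppose that $\supp\hat f$ lies in an open ball $B(\xi_0,\delta)$ with
\[
|\xi_0|^2-2\delta|\xi_0|>R^2 .
\]
The Paley--Wiener estimates then give $\|f(\cdot+iy)\|_p\le Ce^{-y\cdot\xi_0+\delta|y|}$.

Let $F\in\cA^q$. By the sub-mean value inequality, $F$ is bounded on each tube $\{|y|\le A\}$, where $f$ decays rapidly. We may therefore shift the contour, and for every $y$,
\[
|\ell(F)|^q=\Big|\int_{\R^d}(fF)(x+iy)\,dx\Big|^q\le Ce^{-qy\cdot\xi_0+q\delta|y|}\,\|F(\cdot+iy)\|_q^q .
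\]
Integrate the resulting lower bound for $\|F(\cdot+iy)\|_q^q$ against $\rho_t$ over the ball $|y-qt\xi_0/2|\le1$. For $t\ge1$ this gives
\[
M_q(t,F)\ge c\,t^{-d/2}\exp\Big(\frac{q^2t}4\big(|\xi_0|^2-2\delta|\xi_0|\big)\Big)|\ell(F)|^q\ge c\,e^{Kt}|\ell(F)|^q .
\]
So \eqref{3.1} holds. Since $4K/(pq)=R^2/(p-1)$, Proposition \ref{Prop3.1} proves \eqref{1.3} for $\al=1$ and such $f$.

For general $f$, choose real functions $\chi\in C_c^\infty$ and $\eta\in\mathcal S$ with $\chi(0)=\eta(0)=1$ and $\supp\hat\eta\subset\{|\xi|\le1\}$. The functions $f_n=\eta(x/n)\chi(D/n)f$ belong to $\cT$, have spectrum in $\{|\xi|>R-2/n\}$, and converge to $f$ in $L^p$. Hence \eqref{1.3} holds for $\al=1$.

For $\al<1$ we use subordination. There are probability measures $\sigma_t$ on $(0,\infty)$ with $\int e^{-as}d\sigma_t(s)=e^{-ta^\al}$ for all $a\ge0$. Then $e^{-t\Lambda^{2\al}}f=\int e^{s\Delta}f\,d\sigma_t(s)$, and \eqref{1.3} follows from the case $\al=1$. Finally, \eqref{1.3} and H\"older's inequality give
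\begin{equation}\label{3.10}
\re\int_{\R^d}\big(f-e^{-t\Lambda^{2\al}}f\big)|f|^{p-2}\bar f\,dx\ge\big(1-e^{-tR^{2\al}/(p-1)^\al}\big)\|f\|_p^p .
\end{equation}
Dividing by $t$ and letting $t\to0$ yields \eqref{1.4}. \eop

\section{The proof of Theorems \ref{Thm2} and \ref{Thm3}}

\subsection{The upper bounds in Theorem \ref{Thm2}}

Take $\kappa=0$. Let $0\not\equiv f\in\cT$ have spectrum in $\{|\xi|\le R\}$, and put $M(t)=M_p(t,f)$. By Lemma \ref{Lem2.2}(iii) and the Cauchy--Schwarz inequality, $\dot M^2\le M\ddot M$. So $\log M$ is convex.

For every $R'>R$ we have $\|f(\cdot+iy)\|_p\le Ce^{R'|y|}$. Hence $\limsup_{t\to\infty}t^{-1}\log M(t)\le p^2R^2/4$, and by convexity $\dot M\le\frac14p^2R^2M$ for all $t>0$. Letting $t\to0$ in \eqref{2.6}, we get
\begin{equation}\label{4.1}
\int_{\R^d}|f|^{p-2}|\nabla f|^2dx\le R^2\|f\|_p^p .
\end{equation}
This extends to every $f\in L^p$ with spectrum in $\{|\xi|\le R\}$, because $\eta(x/n)f\to f$ in $W^{1,p}$.

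Now let $f$ be as in Theorem \ref{Thm2}, and set $u=|f|^{p/2}$. Integration by parts gives
\begin{equation}\label{4.2}
\|\nabla u\|_2^2=\frac{p^2}4\int_{\R^d}|f|^{p-2}|\nabla f|^2dx=\frac{p^2}{4(p-1)}\int_{\R^d}(-\Delta f)|f|^{p-2}f\,dx .
\end{equation}
Thus \eqref{4.1} proves the upper bound in \eqref{1.5}. The upper bound in \eqref{1.6} follows from $\|\Lambda^\al u\|_2\le\|u\|_2^{1-\al}\|\nabla u\|_2^\al$.

\subsection{The lower bounds in Theorem \ref{Thm2}}

The lower bound in \eqref{1.5} follows from \eqref{4.2} and \eqref{1.4}. For \eqref{1.6} we may assume $R_1=1$ and $\|f\|_p=1$.

Write $a^{\langle r\rangle}=|a|^r\sgn a$ and $g=f^{\langle p/2\rangle}$. Then $g$ is $C^1$, $|g|=u$, and $\|\nabla g\|_2\le pR_2/2$. For real $a,b$,
\[
(a-b)\big(a^{\langle p-1\rangle}-b^{\langle p-1\rangle}\big)\le2\big(a^{\langle p/2\rangle}-b^{\langle p/2\rangle}\big)^2 .
\]
Indeed, for equal signs this follows from the arithmetic-geometric mean inequality, and for opposite signs the left side is at most $2(|a|^p+|b|^p)$.

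Let $Y$ be a standard Gaussian vector in $\R^d$ and $T=\sqrt{2(p-1)}$, so that $e^{(p-1)\Delta}f=\E f(\cdot+TY)$. We apply \eqref{3.10} with $\al=1$ and $t=p-1$, and symmetrize. With $\tilde f=f(\cdot+TY)$, this gives
\begin{equation}\label{4.3}
\frac12\le1-e^{-1}\le\frac12\,\E\int_{\R^d}(\tilde f-f)\big(\tilde f^{\langle p-1\rangle}-f^{\langle p-1\rangle}\big)dx\le\E\|g(\cdot+TY)-g\|_2^2 .
\end{equation}

To pass from $g$ to $u$, fix $x$ and $Y$ and put
\[
v(s)=g(x+sY),\qquad\psi(s)=|v(s)|-|v(0)|,\qquad S=\sup_{[0,T]}|\psi| .
\]
If $v$ has no zero in $[0,T]$, then $|v(T)-v(0)|\le S$. Otherwise $|v(0)|\le S$ and $|v(T)|\le2S$. Since $\psi(0)=0$ and $|\psi'|\le|v'|$, in both cases
\[
|v(T)-v(0)|^2\le9S^2\le18\int_0^T|\psi|\,|v'|\,ds .
\]
By Plancherel's theorem,
\[
\E\|u(\cdot+sY)-u\|_2^2=2\int_{\R^d}\big(1-e^{-s^2|\xi|^2/2}\big)|\hat u|^2d\xi\le2s^{2\al}\|\Lambda^\al u\|_2^2 .
\]
Also $\E\|Y\cdot\nabla g\|_2^2=\|\nabla g\|_2^2$, and $T^{1+\al}\le2p$. Hence \eqref{4.3} and the Cauchy--Schwarz inequality give
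\[
\frac12\le18\sqrt2\,T^{1+\al}\|\Lambda^\al u\|_2\|\nabla g\|_2\le18\sqrt2\,p^2R_2\|\Lambda^\al u\|_2 .
\]
As $36\sqrt2<51$, this proves \eqref{1.6}.

Finally take $R_1=\frac342^j$ and $R_2=\frac832^j$. Then \eqref{1.6} gives \eqref{1.2} with the constants $(242p^2)^{-2/p}\ge10^{-3}$ and $(4p/3)^{2/p}\le3$. \eop

\subsection{Heat smoothing in Gauss space}

We prove \eqref{1.7}. Take $\kappa=1$. The projection onto polynomials of degree less than $k$ is continuous on $L^p(\gamma)$, so polynomials in the $k$-tail are dense in the $k$-tail. We may thus assume that $f=\sum_{|\beta|\ge k}b_\beta H_\beta$ is a finite combination of Hermite polynomials.

Let $F\in\cA^q$, $t\ge3$ and $x\in\R^d$. On the ball $\{z:|z-x|\le e^{t/2}\}$ we have $\rho_t(z)\ge ce^{-dt}e^{-|x|^2/8}$. Cauchy's estimates and the sub-mean value inequality give, for each multi-index $\beta$,
\[
|\pa^\beta F(x)|^q\le Ce^{-\frac{q|\beta|t}2}e^{-dt}\int_{|z-x|\le e^{t/2}}|F|^q\le Ce^{-\frac{q|\beta|t}2}e^{|x|^2/8}M_q(t,F).
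\]
This justifies the integration by parts $\ell(F)=\sum_\beta b_\beta\int\pa^\beta F\,d\gamma$, and shows that \eqref{3.1} holds with $K=qk/2$. Since $4K/(pq)=2k/p$, Proposition \ref{Prop3.1} gives \eqref{1.7}. The bound for $Lf$ follows from $f=-\int_0^\infty e^{tL}Lf\,dt$. \eop

\section{Optimality}

\subsection{The Euclidean constants}

For $p=2$, the optimality in Theorem \ref{Thm1} is clear from Plancherel's theorem. Let $p>2$. We construct real functions with spectrum on the unit sphere which, as $d\to\infty$, are approximate eigenfunctions of $-\Delta$ in $L^p$ with eigenvalue $p-1$ or $1/(p-1)$. The facts on Bessel functions used below are in \cite{Wat}.

Let $d$ be large and even, and let $\beta=\lfloor d/p+\sqrt d\rfloor$, so that $\beta<d/2-1$. Define
\[
f(x)=|x|^{-\beta}J_n(|x|),\qquad\text{where}\quad n=\beta\quad\text{or}\quad n=d-2-\beta .
\]
Then $f$ is smooth, and $f\in L^p$ because $\beta p>d$.

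To find the spectrum, write $j_m=|x|^{-m}J_m(|x|)$. The spectrum of $j_{d/2-1}$ is the unit sphere, and $j_{m-1}=(x\cdot\nabla+2m)j_m$. Hence $j_\beta$ has spectrum on the sphere, which settles the case $n=\beta$. In the other case $f=|x|^{2m}j_{d/2-1+m}$ with $m=d/2-1-\beta\ge1$. So $\hat f$ is a multiple of $\Delta^m(1-|\xi|^2)_+^{m-1}$, which vanishes off the sphere.

Put $|x|=ne^s$, $v(s)=J_n(ne^s)$ and $a=\beta-d/p$. Thus $a\sim\sqrt d$, while $n$ is comparable to $d$. The $L^p(\R^d)$ norm of a function $|x|^{-\beta}V(s)$ is a fixed multiple of $\|V\|_*=\|e^{-as}V\|_{L^p(\R)}$. We have
\begin{equation}\label{5.1}
v''=n^2(1-e^{2s})v,\qquad
\Delta f=\frac{|x|^{-\beta}e^{-2s}}{n^2}\Big(v''+(d-2-2\beta)v'-\beta(d-2-\beta)v\Big).
\end{equation}
From $|J_n'|\le1$ and $J_n(n)\ge cn^{-1/3}$ we get $\|v\|_*\ge c/n$. On the other hand $|v|\le1$, and Kapteyn's inequality reads
\[
|v(s)|\le\exp\Big(-n\int_s^0\sqrt{1-e^{2\tau}}\,d\tau\Big),\qquad s\le0 .
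\]
Hence, for each $\delta>0$ and large $d$, we have $e^{-as}|v(s)|\le e^{-a|s|}$ on $|s|\ge\delta$. It follows that for every continuous function $\omega$ with $|\omega(s)|\le Ce^{C|s|}$,
\begin{equation}\label{5.2}
\|(\omega-\omega(0))v\|_*=o(\|v\|_*)\qquad\text{as }d\to\infty .
\end{equation}
In particular $\|e^{-2s}v''\|_*=o(n^2\|v\|_*)$. Taylor's formula with step $h>0$ gives
\[
\|e^{-2s}v'\|_*\le e^{(a+2)h}\Big(\frac2h\|e^{-2s}v\|_*+h\|e^{-2s}v''\|_*\Big).
\]
Taking $h=A/n$, and letting first $d\to\infty$ and then $A\to\infty$, we obtain $\|e^{-2s}v'\|_*=o(n\|v\|_*)$. Now \eqref{5.1} and \eqref{5.2} show that
\begin{equation}\label{5.3}
\|\Delta f+\lambda f\|_p=o(\|f\|_p),\qquad
\lambda=\lim_{d\to\infty}\frac{\beta(d-2-\beta)}{n^2}=
\begin{cases}p-1,&n=\beta,\\ (p-1)^{-1},&n=d-2-\beta.\end{cases}
\end{equation}

By Duhamel's formula, $\|e^{t\Delta}f-e^{-\lambda t}f\|_p\le\min(t\|\Delta f+\lambda f\|_p,\,2\|f\|_p)$. For $0<\al<1$ we have
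\begin{equation}\label{5.4}
\Lambda^{2\al}f=\frac\al{\Gamma(1-\al)}\int_0^\infty(f-e^{t\Delta}f)\,\frac{dt}{t^{1+\al}} .
\end{equation}
Therefore $\|\Lambda^{2\al}f-\lambda^\al f\|_p=o(\|f\|_p)$ for all $0<\al\le1$. With $\lambda=(p-1)^{-1}$, this shows that the constant in \eqref{1.4} is optimal. So is the one in \eqref{1.3}, which implies \eqref{1.4}. By \eqref{4.2}, the two choices of $n$ give the optimality of the two constants in \eqref{1.5}.

For the upper constant in \eqref{1.6}, take $n=\beta$ and $u=|f|^{p/2}$. Herbst's inequality \cite{He} and \eqref{5.2} give
\[
\|\Lambda^\al u\|_2\ge2^\al\frac{\Gamma(\frac{d+2\al}4)}{\Gamma(\frac{d-2\al}4)}\,\big\||x|^{-\al}u\big\|_2
=(1+o(1))\Big(\frac d{2n}\Big)^\al\|u\|_2 .
\]
Since $d/(2n)\to p/2$, the proofs of Theorems \ref{Thm1} and \ref{Thm2} are complete. \eop

\subsection{The Gaussian constant}

Let $d=1$, and let $G_b$ be the centered normal density of variance $b$. Take $b=q/2$ and $f=G_b^{(k)}/G_1$, which is in the $k$-tail. Let $H_k$ be the monic Hermite polynomial. Since $p-1=p/(2b)$, a change of variable gives
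\[
\|f\|_{L^p(\gamma)}=Cb^{-k/2}\big\|H_k(x)e^{-x^2/4}\big\|_{L^p(dx)}\le Cb^{-k/2}\sqrt{k!}\,,
\]
with $C$ independent of $k$. The last step uses that the normalized Hermite functions are uniformly bounded in $L^2$ and in $L^\infty$.

We test $e^{tL}f$ against $e^{ax-qa^2/2}$, which has norm one in $L^q(\gamma)$. We have
\[
e^{tL}e^{ax}=e^{ae^{-t}x+a^2(1-e^{-2t})/2},\qquad\int_\R fe^{ax}d\gamma=(-a)^ke^{ba^2/2}.
\]
Put $\tau_t=q-1+(1-b)e^{-2t}$, so that $\tau_0=b$. Then
\[
\|e^{tL}f\|_{L^p(\gamma)}\ge\sup_{a>0}e^{-kt}a^ke^{-\tau_ta^2/2}=e^{-kt}\Big(\frac k{e\tau_t}\Big)^{k/2}.
\]
By Stirling's formula,
\[
\liminf_{k\to\infty}\bigg(\frac{\|e^{tL}f\|_{L^p(\gamma)}}{\|f\|_{L^p(\gamma)}}\bigg)^{1/k}\ge e^{-t}\Big(\frac b{\tau_t}\Big)^{1/2}=1-\frac{2t}p+O(t^2).
\]
Letting $t\to0$ completes the proof of Theorem \ref{Thm3}. \eop

\subsection{The range of $p$}

Let $1<p<2$ and $\ep>0$. Heilman and Ivanisvili \cite[Theorem 1.2 and (2.4)]{HI} construct integers $d,k\ge1$ and a real trigonometric polynomial $P$ on $\mathbb T^d$, with no frequencies in $\{|\xi|^2<k\}$, such that
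\[
\|\Delta P\|_{L^p(\mathbb T^d)}<\ep k\|P\|_{L^p(\mathbb T^d)} .
\]
Let $\eta$ be as in Section 3. The function $f=\eta(\delta x)P(x)$ has spectrum in $\{|\xi|\ge R\}$ with $R=\sqrt k-\delta$. As $\delta\to0$, the ratio $\|\Delta f\|_p/\|f\|_p$ tends to the corresponding ratio for $P$. So $\|\Delta f\|_p<\ep R^2\|f\|_p$ for small $\delta$. By \eqref{5.4},
\[
\|\Lambda^{2\al}f\|_p\le C_\al\|\Delta f\|_p^\al\|f\|_p^{1-\al}\le C_\al\ep^\al R^{2\al}\|f\|_p ,
\]
where $C_\al$ depends only on $\al$. By H\"older's inequality, \eqref{1.1} cannot hold with $c>0$ independent of $d$.

\section{Appendix}

\noindent{\it Proof of Lemma \ref{Lem2.1}:} (i) If $\kappa=0$, then
\[
a_t=\frac1{2t},\qquad\ddot Q_t=\frac{2|y|^2}{t^3},\qquad\sum_j|\pa_j\dot Q_t|^2=\frac{|y|^2}{t^4},\qquad(\log c_t)''=\frac d{2t^2}.
\]
If $\kappa=1$, write $E=e^t$. Then $a_t=E/(E^2-1)$, $(\log c_t)''=d/(2\sinh^2t)$, and
\[
\ddot Q_t=\frac{E(E-1)|x|^2}{(E+1)^3}+\frac{E(E+1)|y|^2}{(E-1)^3},\qquad
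\sum_j|\pa_j\dot Q_t|^2=\frac{E^2|x|^2}{(E+1)^4}+\frac{E^2|y|^2}{(E-1)^4}.
\]
The assertions follow in both cases.

(ii) Let $\omega_t=-\dot Q_t$. It equals $|y|^2/t^2$ if $\kappa=0$, and $E|x|^2/(E+1)^2+E|y|^2/(E-1)^2$ if $\kappa=1$. In both cases $\omega_t=e^{\kappa t}\sum_j|\pa_jQ_t|^2$.

Uniformly for $t\ge t_0$, we have $|\pa_t^2Q_t|+|\pa_t^3Q_t|\le C\omega_t$ and $Q_t-Q_{t+1}\ge c\,\omega_t$. Moreover $a_t$ and the first three derivatives of $\log c_t$ are bounded there. Consequently, for $0\le n\le3$,
\[
|\pa_t^n\rho_t|\le C(1+\omega_t)^3\rho_t\le C\rho_{t+1}.
\]
Finally $\sum_j|D_j\rho_t|^2/\rho_t=e^{\kappa t}\omega_t\rho_t$. Together with \eqref{2.4}, this gives the second bound in \eqref{2.5}. \eop

The next lemma shows that the zeros of $F$ contribute nothing when we integrate by parts.

\begin{Lemma}\label{Lem6.1}
Let $F\not\equiv0$ be entire. Then $|F|^{r-2}|\pa F|^2\in L^1_{loc}$ for every $r>0$. Moreover,
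\[
|F|^r\in W^{2,1}_{loc}\ \ (r>1),\qquad|F|^r\in W^{4,1}_{loc}\ \ (r\ge2),\qquad|F|^{r-2}\bar F\in W^{1,1}_{loc}\ \ (1<r\le2),
\]
and the weak derivatives agree with the classical ones off the zero set of $F$.
\end{Lemma}

\noindent{\it Proof:} The functions $U_\delta=(|F|^2+\delta)^{r/2}$ are smooth and subharmonic, and converge locally uniformly as $\delta\to0$. Their Laplacians are therefore bounded in $L^1_{loc}$, and Fatou's lemma gives the first claim.

By the chain rule, a derivative of order $n$ of $U_\delta$ is a sum of terms bounded by
\[
C(|F|^2+\delta)^{\frac{r-j}2}\prod_{i=1}^j|\pa^{n_i}F|,\qquad n_1+\dots+n_j=n,\quad n_i\ge1 .
\]
If $j\le r$, such a term is locally bounded uniformly in $\delta\le1$. Suppose $j>r$, and that either $r>1$ and $n\le2$, or $r>2$ and $n\le4$. Then $r-j>-2$ and at least two of the $n_i$ equal $1$. The term is thus locally dominated by $C|F|^{r-j}|\pa F|^2$, which is locally integrable by the first claim. Dominated convergence proves the assertions on $|F|^r$, the case $r=2$ being trivial.

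Similarly, for $1<r\le2$ the first derivatives of $(|F|^2+\delta)^{r/2-1}\bar F$ are dominated by $C|F|^{r-2}|\pa F|$. This function lies in $L^2_{loc}$, by the first claim with $2r-2$ in place of $r$. \eop

\noindent{\it Proof of Lemma \ref{Lem2.2}:} By \eqref{2.5} we may differentiate under the integral sign, so $\dot M=\int U\dot\rho_t$ and $\ddot M=\int U\ddot\rho_t$. Let $\chi_n(z)=\chi_0(z/n)$, where $\chi_0\in C_c^\infty(\C^d)$ is radially nonincreasing and equals $1$ near the origin. For fixed $t$, every spatial derivative of $\rho_t$, multiplied by any polynomial in $(\kappa x,y)$, is $O(\rho_{t+1})$. Both $U\rho_{t+1}$ and $|F|^{r-1}|H|\rho_{t+1}$ are integrable. Hence, if we insert $\chi_n$ and integrate by parts using Lemma \ref{Lem6.1}, all terms in which a derivative falls on $\chi_n$ tend to zero.

(i) From \eqref{2.2} and \eqref{2.3} we get
\[
\dot M=e^{\kappa t}\lim_n\int\chi_n\sum_jU_{j\bar j}\,\rho_t,\qquad
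\ddot M=\lim_n\int\chi_n\sum_{j,k}U_{j\bar k}\,D_j\bar D_k\rho_t ,
\]
where $U_{j\bar k}=\frac{r^2}4|F|^{r-2}F_j\overline{F_k}$. The first formula in \eqref{2.6} follows by monotone convergence. The second follows by dominated convergence, using \eqref{2.5} and the first formula at time $t+1$.

(ii) We use the last expression in \eqref{2.2}, together with
\[
\bar\pa_k\big(|F|^{r-2}\bar FH\big)=\frac r2|F|^{r-2}\overline{F_k}\,H .
\]
The right side of \eqref{2.7} converges absolutely by the Cauchy--Schwarz inequality, \eqref{2.5} and (i).

(iii) The transpose of $L$ is $\sum_j\pa_jD_j$, so $\dot M=-\lim_n\int\chi_n(LU)\rho_t$. The function $(LU)\rho_t$ is integrable, because $|LU|\le C(|F|^{r-1}|LF|+|F|^{r-2}|\pa F|^2)$ and $LF\in\cT$.

Now let $r\ge2$, and let $\bar L$ be the operator conjugate to $L$. By \eqref{2.3}, $\ddot M=\lim_n\int\chi_n(L\bar LU)\rho_t$. Off the zero set we can write locally $U=G\bar G$ with $G=F^{r/2}$ holomorphic. Then
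\[
L\bar LU=|LG|^2=U^{-1}|LU|^2\ge0,
\]
and monotone convergence finishes the proof. \eop

\end{document}
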